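# The Correlation Length of Disordered Spirals and the Spin Glass Phase of Cuprates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scale on which quenched dipolar disorder of strength $\lambda$ destroys spiral order in two dimensions. For the lattice model on its Nishimori line we prove that the spin correlation at distance $e^{s/\lambda}$ tends to $(1-3s/4\pi)_+^{8/3}$ as $\lambda\to0$, and that the correlation length is $\exp[(4\pi/3+o(1))/\lambda]$. The same length is an upper bound at every anisotropy and every temperature, including zero. Its exponent is one third of the zero temperature value implied by the renormalization group of Hasselmann, Castro Neto and Morais Smith. The proof consists of two matching renormalization inequalities, with topological defects included. We also show that the mean free energy of a defect is bounded in the system size for every $\lambda>0$.

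## Introduction

In the spin glass (SG) regime of $\rm La_{2-x}Sr_xCuO_4$ (LSCO), the magnetic correlations are incommensurate but short ranged. Hasselmann, Castro Neto and Morais Smith [1,2] attributed both features to localized holes. Each hole frustrates the antiferromagnet like a dipole [3]. The polarized part of the dipoles twists the spins into a spiral [4], and the random part acts on the spiral as a quenched non-Abelian gauge field of variance $\lambda$. At the isotropic point of this model, with reduced temperature $t$, the renormalization group (RG) equations of [1] are

$$2\pi\,\partial_\ell t=t^2+\lambda t,\qquad 4\pi\,\partial_\ell\lambda=\lambda^2. \tag{1}$$

They give $\ln\xi\simeq2\pi/(t+\lambda/2)$ for the correlation length, which is $4\pi/\lambda$ at $T=0$. A separate free energy argument in [1] gives a threshold $\lambda_c=\pi/8$ for topological defects. Later analytical arguments and simulations also found an exponentially large $\xi$ in non-collinear magnets with random bonds [5].

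For clean non-Abelian magnets, Polyakov's prediction of exponential decay [6] has recently been proved [7–9], and the mass of the $O(4)$ model is known asymptotically [10]. These results concern ferromagnetic couplings and do not cover frustration. The random gauge model has been studied rigorously on its Nishimori line [11], where it is the inference problem of group synchronization. It orders in three dimensions [12,13], while a Mermin–Wagner argument excludes order in two [12]. Nahum and Jacobsen [14] raised the question of its two-dimensional beta function. For a related decoherence problem, Ma, Sarma and Xu [15] proved a power law bound and argued for exponential decay with replicas. We know of no earlier rigorous determination of the correlation scale of the disordered model.

We here determine this scale, with its exact constant, and the decay of correlations below it. A Ward identity first shows that the stiffness drops by at least $3/4\pi$ per unit of logarithmic length. A block spin construction then shows that this rate is attained. The coefficient is three times the one in the second of eqs. (1). Neither step uses replicas or discards large fields. We finally return to the topological defects.

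## Derivation of the model

The spiral is described by a frame $R_x=(\mathbf n_1,\mathbf n_2,\mathbf n_3)\in SO(3)$ at each site of a finite domain $\Lambda\subset\mathbb Z^2$ with free boundary. We identify $\omega\in\mathbb R^3$ with the generator $\omega\times$, and write $|U|$ for the angle of a rotation $U$. The minimally coupled Hamiltonian is

$$\tilde H=\frac12\sum_{\langle xy\rangle}\sum_k p_k\,|\mathbf n_k(x)-U_{xy}\mathbf n_k(y)|^2,\qquad p_k=J_k/T. \tag{2}$$

The rotations $U_{xy}=U_{yx}^{-1}$ are independent, with density $\rho(U)\propto\exp(\mathrm{tr}\,U/2\lambda)$ relative to Haar measure. For small $\lambda$ one has $U=e^{\mathbf Q}$, where $\mathbf Q$ is asymptotically Gaussian with variance $\lambda$ per component. The continuum form of (2) is $\frac12p_k(\partial_\mu\mathbf n_k+\mathbf Q_\mu\times\mathbf n_k)^2$, which is the coupling of [1] in the same normalization. Ref. [1] omits the $\mathbf Q^2$ term. At the isotropic point $p_k=1/4t$ this term does not depend on the spins.

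With $\mathbb E$ the disorder average, we study

$$\Gamma(x,y)=\tfrac13\sum_k\mathbb E\langle\mathbf n_k(x)\cdot\mathbf n_k(y)\rangle .$$

Its value on the Nishimori line $p_k=1/2\lambda$, that is $t=\lambda/2$, is denoted $\Gamma_N$.

Gauge transformations act by $U^h_{xy}=h_xU_{xy}h_y^{-1}$. As $\rho$ is a class function, a change of variables gives

$$\mathbb E f(U^h)=\mathbb E[f\,\mathcal D_h],\qquad \mathcal D_h=\prod_{\langle xy\rangle}\frac{\rho(U_{xy}h_yh_x^{-1})}{\rho(U_{xy})}. \tag{3}$$

We call a bounded matrix function $F$ of finitely many bonds a *transporter* if $F(U^h)=h_xF(U)h_y^{-1}$. Its mean is a multiple of the identity, which we treat as a number. We set $\|F\|^2=\frac13\mathbb E\,\mathrm{tr}F^TF$. For any $p_k$, the matrix $\langle R_xR_y^{-1}\rangle$ is a transporter with mean $\Gamma$ and norm at most one. On the Nishimori line we call it $N$.

On that line the Gibbs weight is proportional to $\prod\rho(R_x^{-1}U_{xy}R_y)$. Following Nishimori [11], substitute $U\to U^{R^{-1}}$ in $\mathbb E\,\mathrm{tr}F$ and average over $R$. Since $\mathrm{tr}FN^T$ is gauge invariant, this gives $\mathbb E\,\mathrm{tr}F=\mathbb E\,\mathrm{tr}FN^T$ for every transporter in $\Lambda$. Hence

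$$\Gamma_N=\|N\|^2=\max_F\frac{(\mathbb EF)^2}{\|F\|^2},\qquad |\Gamma|\le\Gamma_N^{1/2}. \tag{4}$$

In particular $\Gamma_N$ increases with $\Lambda$, and we write $\Gamma_N(x-y)$ for its infinite volume limit.

Let $\beta_0=3/4\pi$, and let $\xi_-$ and $\xi_+$ be the lower and upper limits of $-|x|/\ln\Gamma_N(x)$ as $|x|\to\infty$. We shall prove that, as $\lambda\to0$,

$$\Gamma_N(x)\to(1-\beta_0s)_+^{8/3}\quad\text{if }\lambda\ln|x|\to s, \tag{5}$$

$$\lambda\ln\xi_\pm\to4\pi/3. \tag{6}$$

We also prove that $\xi_+$ is finite for every $\lambda>0$. By (4), the upper bounds extend to all $p_k$, uniformly in $\Lambda$, and therefore to the limit $T\to0$.

## Renormalization

Constants $C$ may change from line to line. They do not depend on $\lambda$ or on the length scales.

**Stiffness of a block.** Let $X_e$ be $\lambda^{-1}\sin|U_e|$ times the unit axis of $U_e$. Then $\partial_\tau\ln\rho(U_ee^{\tau\omega})=-\omega\cdot X_e$ at $\tau=0$. The $X_e$ are independent and centred. By partial integration each component has variance $\mathbb E\,\mathrm{tr}U_e/3\lambda\le1/\lambda$. Write $X(f)=\sum_ef_eX_e$, summed over positively oriented bonds, and $(du)_{xy}=u_y-u_x$. For $h=e^{\tau u\omega}$,

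$$\partial_\tau\mathcal D_h|_{\tau=0}=-\omega\cdot X(du). \tag{7}$$

Together with (3), this is a local Ward identity of the type used in [16].

Tile the plane with blocks $b=z+[0,L]^2$, $z\in L\mathbb Z^2$. A block owns the bonds $(x,x+e_\mu)$ with $x\in z+[0,L)^2$, which include all bonds at its interior sites. Let $P_b$ be the conditional expectation onto functions that are gauge invariant at these interior sites. It acts only on the bonds of $b$. We write $P$ for the product of the $P_b$ over the blocks involved. Define

$$Y_{b\mu}=\frac1L\,P_b\!\!\sum_{e\in b,\;e\parallel\mu}\!\!X_e,\qquad \mathbb E\,Y^i_{b\mu}Y^j_{b\nu}=\kappa(L)\,\delta^{ij}\delta_{\mu\nu}.$$

The form of the covariance follows from spin rotations and lattice reflections. The bonds along the rim of $b$ do not spoil it, as they are independent of the others and unaffected by $P_b$. The stiffness $\kappa(L)$ is the Fisher information about a twist of the boundary, and $\kappa(1)\le1/\lambda$. As in [9], we compare it across scales by subdividing a block.

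Suppose $\kappa(L)\le\bar\kappa\le1/\lambda$. For $\ell$ above a large constant, set $r_0=\ell(\lambda\bar\kappa)^{-1/2}$ and $r_1=e^\ell r_0$. Our test function is Kelvin's solution of plane elasticity,

$$u_\mu(z)=\frac1\ell\Big[\delta_{\mu1}\ln\frac{r_1}{|z|}+\frac{z_\mu z_1}{3|z|^2}\Big],\qquad r_0\le|z|\le r_1 .$$

Continue it to a smooth even function equal to $\delta_{\mu1}$ for $|z|\le r_0/2$ and to zero for $|z|\ge2r_1$, with $|\nabla^nu|\le C/(\ell|z|^n)$ for $n=1,2$. In the annulus, the strain $u_{\mu\nu}=\frac12(\partial_\mu u_\nu+\partial_\nu u_\mu)$ has polar components

$$(u_{rr},u_{\varphi\varphi},u_{r\varphi})=\frac{1}{\ell|z|}\big(-\cos\varphi,\ \tfrac13\cos\varphi,\ \tfrac13\sin\varphi\big).$$

Therefore

$$\sum_{z\in\mathbb Z^2}\sum_{\mu\nu}u_{\mu\nu}(z)^2=\frac1{\beta_0\ell}+O(\ell^{-2}). \tag{8}$$

Take a block $B$ of side $ML$ with $M\ge(\bar\kappa+\ell)r_1$, and let $f=Y^3_{B1}$. Then

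$$\kappa(ML)=\mathbb Ef^2=M^{-1}\sum_{b\subset B}\mathbb E[fY^3_{b1}].$$

Let $u^b_\mu$ be $u_\mu$ dilated by $L$ and centred on $b$. Call $b$ a bulk block if its centre is farther than $2r_1L$ from the boundary of $B$. For such a block, $h=\exp(\tau u^b_\mu\omega)$ leaves $f$ fixed and rotates $Y_{b\mu}$ rigidly. By (3) and (7),

$$\delta_{\mu1}\,\mathbb E[f\,\omega\times Y_{b\mu}]=-\mathbb E[f\,Y_{b\mu}\;\omega\cdot X(du^b_\mu)].$$

Apply $\omega\times$, and sum over an orthonormal basis $\omega$ and over $\mu$. Since $Pf=f$ and $du^b_\mu$ vanishes on $b$, we get

$$\mathbb E[fY_{b1}]=\tfrac12\sum_\mu\mathbb E\big[f\;PX(du^b_\mu)\times Y_{b\mu}\big]. \tag{9}$$

We replace a fraction $\theta$ of each bulk term by the right side of (9). This gives $\kappa(ML)=\mathbb E[fZ^3]$, and hence $\kappa(ML)\le\mathbb E(Z^3)^2$, where $Z$ is a sum of one-block and two-block terms. Terms belonging to different sets of blocks are orthogonal. The one-block terms contribute at most $[(1-\theta)^2+Cr_1/M]\bar\kappa$.

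For the two-block terms, let $b'$ lie at relative position $z$ from $b$, in block units. On $b'$ we replace $du^b_\mu$ by its central value. A pair of bulk blocks then contributes

$$\frac\theta M\sum_{\mu\nu}u_{\mu\nu}(z)\,Y_{b'\nu}\times Y_{b\mu}$$

to $Z$. Each component of the cross product has variance at most $2\bar\kappa^2$. The sum of the variances over unordered pairs is thus at most $\theta^2\bar\kappa^2$ times (8). Pairs with only one bulk block add at most $C\theta^2\bar\kappa^2r_1/M\ell$.

The error in $du^b_\mu$ on $b'$ has Euclidean norm at most $C/(\ell|z|^2)$ and vanishes for $|z|<r_0/4$. The resulting error in $Z^3$ has variance at most $C\theta^2\bar\kappa/(\lambda\ell^2r_0^2)=C\theta^2\bar\kappa^2/\ell^4$. Altogether,

$$\kappa(ML)\le\Big[(1-\theta)^2+\frac C{\bar\kappa+\ell}\Big]\bar\kappa+\theta^2\bar\kappa^2\,\frac{1+C/\ell}{\beta_0\ell}.$$

Minimizing over $\theta$ gives the first RG inequality,

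$$\kappa(ML)\le\bar\kappa\,\frac{\bar\kappa+C}{\bar\kappa+\beta_0\ell}. \tag{10}$$

Iterate (10) from $L_0=1$ and $\bar\kappa_0=1/\lambda$, always with the smallest admissible $M$, to obtain scales $L_j$ and bounds $\bar\kappa_j$. Because $\ln y\ge1-1/y$, the quantity $\bar\kappa_j+\beta_0\ell\ln\bar\kappa_j$ drops by at least $\beta_0\ell-C$ per step. Thus $\bar\kappa_j\to0$ for every $\lambda$.

For small $\lambda$ choose $\ell=\lambda^{-1/2}$. As long as $\bar\kappa_j$ exceeds a fixed $\varepsilon>0$, we have $\ln(L_{j+1}/L_j)=\ell+O(\ln\lambda^{-1})$ and $j=O(\lambda^{-1/2})$, so that

$$\bar\kappa_j\le\lambda^{-1}-\beta_0\ln L_j+O(\lambda^{-1/2}\ln\lambda^{-1}). \tag{11}$$

**Upper bounds on correlations.** We now use the Mermin–Wagner argument on nested annuli, compare [15], with the renormalized stiffness in each annulus. Let $\lambda\ln|x-y|\to s$ and fix $s'<\min(s,1/\beta_0)$. For each $j$ with $\lambda\ln L_{j+1}\le s'$, take the scalar function $\ell^{-1}\ln(r_1/|z|)$, cut off as above and dilated by $L_j$. Centre one copy on $x$ and one on $y$, and label all these functions $u_i$.

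Their gradients occupy disjoint annuli of blocks. The vectors $Z_i=PX(du_i)$ are therefore independent and centred. The error estimate just used shows that their variance per component is $\sigma_i^2\le2\pi\bar\kappa_j(1+C/\ell)/\ell$.

Let $h$ be the product of the $\exp(\tau_iu_i\omega_i)$, with inner annuli on the left. Then $\mathcal D_h$ factorizes over the annuli. Differentiating (3) shows that $\mathbb E[N\prod_{i\in I}\omega_i\cdot Z_i]$ equals $\pm\Gamma_N$ times an ordered product of the generators $\omega_i\times$. Now $\sum_\omega(\omega\times)^2=-2$ over a basis. Bessel's inequality for the orthogonal family $\prod_{i\in I}\omega_i\cdot Z_i$ thus gives

$$\Gamma_N=\|N\|^2\ge\Gamma_N^2\prod_i(1+2/\sigma_i^2).$$

With (11) we obtain

$$\limsup\Gamma_N\le\exp\Big(-\frac2\pi\int_0^{s'}\frac{dv}{1-\beta_0v}\Big)=(1-\beta_0s')^{8/3}.$$

Letting $s'$ increase proves the upper half of (5).

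For exponential decay we need finite twists, which we treat in the spirit of information percolation [17]. Fix a small absolute constant $\varepsilon$, and let $L$ be the first $L_j$ with $\bar\kappa_j\le\varepsilon$. Put $K=\lceil(1+1/\lambda)^2/\sqrt\varepsilon\,\rceil$. Tile the plane with faces of side $\bar\xi=KL$, with $x$ at a corner.

Assign to the corners elements $\sigma$ of $\mathbb Z_4\subset SU(2)$, the lift of the group generated by the half turn about axis 3. Extend $\sigma$ to a continuous $SU(2)$-valued function $h^\sigma$, first on the sides and then on the faces. On each side or face we require the extension to be smooth, to depend only on the corner values, to be constant when these agree, and to satisfy $h^{\sigma\gamma}=h^\sigma\gamma$ for $\gamma\in\mathbb Z_4$. This is possible because $SU(2)$ is simply connected. Only finitely many patterns occur, and we fix them on the unit square and dilate.

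In $SO(3)$ we then have $h_yh_x^{-1}=e^{\alpha_e}$ with $|\alpha_e|\le C/KL$. Among parallel bonds of one block, $\alpha_e$ varies by at most $C/K^2L$. The factor of $\mathcal D_h$ belonging to a block is a product of independent bond factors of mean one. Expanding it gives $\mathcal D_b=1-\sum\alpha_e\cdot X_e$, up to an $L^2$ error of at most $C(1+1/\lambda)^2/K^2$. Hence $\|P_b\mathcal D_b-1\|_2\le C\sqrt\varepsilon/K$.

For a face $\Box$, let $w_\Box(\sigma)$ be the product of its $K^2$ independent factors $P_b\mathcal D_b$. It is nonnegative, has mean one, and satisfies $\|w_\Box-1\|_2^2\le C\varepsilon$. It is unchanged when all four corners are multiplied by the same $\gamma$. Its minimum $\underline w_\Box$ over the $4^4$ patterns has mean $1-q$, with $q\le C\sqrt\varepsilon$.

Let $\mathbf f(U)$ be a vector with $|\mathbf f|\le1$. Assume that $\mathbf f(U^h)=h_x\mathbf f(U)$ whenever $h=1$ at sup-distance $r$ or more from $x$. Choose axis 1 along $\mathbb E\mathbf f$. Freeze $\sigma=1$ at corners $n=\lfloor r/\bar\xi\rfloor$ or more faces away, and average uniformly over the others. With $\mathrm{sgn}\,\sigma_x=\pm1$ the action of $\sigma_x$ on axis 1, eq. (3) gives

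$$|\mathbb E\mathbf f|=\mathbb E\Big[f^1\,\mathrm{Av}_\sigma\,\mathrm{sgn}\,\sigma_x\prod_\Box\big(\underline w_\Box+(w_\Box-\underline w_\Box)\big)\Big].$$

Expand the product, and call a face occupied if its second summand is chosen. Suppose that the corner-connected cluster of occupied faces at $x$ touches no frozen corner. Multiplying $\sigma$ at $x$ and at the corners of the cluster by a generator of $\mathbb Z_4$ reverses the sign of the term, so the term vanishes.

The remaining terms are bounded by the probability that independent faces of density $q$ contain a path of length $n$ from $x$. This is at most $(8q)^n\le e^{-n}$ for small $\varepsilon$. With (11),

$$|\mathbb E\mathbf f|\le e^{1-r/\bar\xi},\qquad \ln\bar\xi\le\frac{4\pi}{3\lambda}+O(\lambda^{-1/2}\ln\lambda^{-1})\quad(\lambda\to0). \tag{12}$$

The length $\bar\xi$ is finite for every $\lambda$. Taking for $\mathbf f$ a column of $N$ gives $\xi_+\le\sqrt2\,\bar\xi$, which proves the upper half of (6).

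**A block spin transformation.** By (4), any transporter gives a lower bound on $\Gamma_N$. We construct one scale by scale. Multiscale estimators appear in [12], and the linear part of our transformation is Bałaban's average of gauge fields [18]. The nonlinear part is chosen to attain $\beta_0$.

Divide the sites into cells of $M\times M$ sites. On a cell let $G$ be the inverse of the free boundary Laplacian $d^*d$ on functions of zero mean, and let $\Pi=dGd^*$ be the projection onto gradients. With $r=1+|x-y|$, the method of images and the standard estimates on the torus give

$$|G|\le C\ln\frac{4M}r,\quad|\nabla G|\le\frac Cr,\quad|\nabla\nabla'G|\le\frac C{r^2},\quad\frac{\mathrm{tr}\,G}{M^2}=\frac{\ln M}{2\pi}+O(1). \tag{13}$$

Given bond rotations $V_e=e^{A_e}$ with $|A_e|\le\pi$, we choose a gauge transformation $g$ in each cell. Here $\delta=\delta(M)$ is small, and the sums run over bonds inside the cell.

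1. If $\sum|V^g_e|^2$ has a minimizer that is unique up to a constant left factor, and if it satisfies $\sum|V^g_e|\le\delta$, use it.
2. Otherwise draw $g$ from Haar measure, conditioned on $\sum|V^g_e|$ being less than twice its minimum. That minimum is then positive.

Let Pol denote the rotation nearest to a matrix in the Hilbert–Schmidt (HS) norm. Ties, here and in the logarithm, are broken uniformly at random. Fix the constant factor in $g$ by $\mathrm{Pol}(\sum_xg_x)=1$. For neighbouring cells $E=(v,w)$ define

$$V'_E=e^{A'_E}=\mathrm{Pol}\Big(\frac1M\sum_{e\text{ from }v\text{ to }w}V^g_e\Big).$$

Under $V\to V^h$ one has, in law, $g_x\to c_vg_xh_x^{-1}$ and $V'\to V'^{\,c}$, with one rotation $c_v$ per cell.

Iterating from $V^{(0)}=U$ gives fields $V^{(k)}$. Their laws are invariant under lattice symmetries and global spin rotations. A site at level $k$ stands for a square of $M^k\times M^k$ original sites. Variables attached to disjoint sets of such sites are independent.

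Write $\|A\|_1$ for the sum of $|A_e|$ over the cell or pair of cells in question. At $A=0$ the minimum in rule 1 is nondegenerate modulo constants. By compactness and the implicit function theorem, the normalized minimizer is unique and analytic for $\|A\|_1\le\delta$, if $\delta$ is small enough. Rule 1 is certain to apply when $\|A\|_1\le\delta'$, for some smaller $\delta'(M)$.

The minimizer solves $d^*\log V^g=0$. Expand $g=\exp(\phi+\phi^{(2)}+\dots)$, and let a bar denote the mean over the two ends of a bond. Then

$$\log V^g=A-d\phi+\Psi-d\phi^{(2)}+\dots,\qquad\Psi=\bar\phi\times(A-\tfrac12d\phi),$$

so that $\phi=Gd^*A$ and $\phi^{(2)}=Gd^*\Psi$ in each cell.

To second order, $A'_E$ is the mean of $\log V^g$ over the bonds joining the two cells. Let $j^E_e=(M-|i|)/M^2$ on the bonds in this pair of cells that are parallel to $E$ and $i$ steps from the joining bonds. Inside each cell $j^E$ is a gradient. Summation by parts therefore gives

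$$A'_E=\mathcal R_1+\mathcal R_2+\mathcal R_3+O_M(\|A\|_1^4),\qquad\mathcal R_1=\sum_ej^E_eA_e,\quad\mathcal R_2=\sum_ej^E_e\Psi_e, \tag{14}$$

where $\mathcal R_3$ is cubic in $A$. Constants in $O_M$ may depend on $M$. As $A'$ is bounded, (14) holds for all $A$. The weights satisfy $|j^E_e|\le1/M$, $\|j^E\|_2\le1$ and $\sum_ej^E_e=M$. Also $\sum_{E\parallel e}j^E_e=1/M$.

We further need a bound that is uniform in $M$ for large fields. In every cell, $\sum|V^g_e|\le C\ln M\,\|A\|_1$. Under rule 2 this follows by comparison with $g=1$. Under rule 1 it is immediate if $\|A\|_1>\delta$. Otherwise it follows from $\log V^g=(1-\Pi)A+O_M(\|A\|_1^2)$ and (13).

Now $|g_xg_y^{-1}|\le|V^g_e|+|A_e|$. By the $L^1$ Poincaré and trace inequalities, the mean distance of $g_x$ from its cell average is at most $CM^{-1}\ln M\,\|A\|_1$, both over the cell and over a side. The identity is a nearest rotation to that average, so the same bound holds for the distance from the identity. Hence, for all $A$,

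$$|A'_E|\le CM^{-1}\ln M\,\|A\|_1 . \tag{15}$$

**The quadratic term.** Write $\mathcal R_2=\sum\mathcal K(e,e')A_e\times A_{e'}$ with $\mathcal K$ antisymmetric. The map $A\mapsto\phi$ has operator norm at most $CM$ and squared HS norm $\mathrm{tr}\,G$. On a joining bond, $\Psi_e=\bar\phi\times A_e-\frac12\phi_x\times\phi_y$. The part of $\mathcal K$ coming from these bonds has squared HS norm at most

$$CM^{-2}\Big[\sum_xG(x,x)+\sum_{x,x'}G(x,x')^2\Big]\le C,$$

where the sums run along one side. Consequently

$$\|\mathcal K\|_{\rm op}\le C,\qquad\|\mathcal K\|^2_{\rm HS}\le C\ln M,\qquad\sum_{|e-e'|\le3}|\mathcal K(e,e')|\le CM\sqrt{\ln M}. \tag{16}$$

We need a sharp bound for the kernel $\mathcal K_0$ of $M^{-1}\sum\Psi_e$, summed over the horizontal bonds inside one cell. Let $\Phi$ map $A$ to the bond function equal to $\bar\phi$ on horizontal bonds and zero on vertical ones. Then $\Phi=\Phi\Pi$, and $M\mathcal K_0$ is the antisymmetric part of $\Pi\Phi^*(1-\Pi)+\frac12\Pi\Phi^*\Pi$. Thus

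$$4M^2\|\mathcal K_0\|_{\rm HS}^2\le2\|\Phi\|_{\rm HS}^2-\|\Pi\Phi\|_{\rm HS}^2=\sum_{q\ne0}\frac{2\|f_q\|^2-\|\Pi f_q\|^2}{\hat q^2}.$$

Here $x_\mu\in\{\frac12,\dots,M-\frac12\}$, $q_\mu\in\frac\pi M\{0,\dots,M-1\}$ and $\hat q_\mu=2\sin(q_\mu/2)$. The function $f_q$ is the average on horizontal bonds of the normalized mode $\cos q_1x_1\cos q_2x_2$, so $\|f_q\|\le1$.

For $q_1\ne0$, consider the gradient of $\sin q_1x_1\cos q_2x_2$. Its horizontal part is proportional to $f_q$. The squared norms of its horizontal and vertical parts are in the ratio $(1-2/M)\hat q_1^2:\hat q_2^2$. Projecting $f_q$ on this gradient gives

$$\|\Pi f_q\|^2\ge(1-2/M)\,\|f_q\|^2\,\hat q_1^2/\hat q^2 .$$

By the symmetry $q_1\leftrightarrow q_2$,

$$4\|\mathcal K_0\|_{\rm HS}^2\le\Big(\frac32+\frac1M\Big)\frac{\mathrm{tr}\,G}{M^2}\le\beta_0\ln M+C. \tag{17}$$

**Flow of the disorder.** At level $k$ we have $\mathbb EA_e=0$ and $\mathbb EA^i_eA^j_{e'}=\delta^{ij}\Sigma(e,e')$. The running disorder strength is

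$$\lambda_k=\sum_{e'\parallel e}\Sigma(e,e')\ge0,\qquad\lambda_0=\lambda+O(\lambda^2).$$

Fix $s<1/\beta_0$. From now on $C$ may depend on $s$, but not on $M$, $k$ or $\lambda$. We first take $M$ large and then $\lambda$ small. We iterate as long as $\lambda_k\le2\lambda/(1-\beta_0s)$.

We begin with $m_k=\mathbb E|A_e|^6$. Joint cumulants vanish unless their bonds form a connected set. The $n$-th cumulant of $\mathcal R_1$ is therefore at most $CM^{2-n}m_k^{n/6}$ for $n\le6$. Since $j^E$ changes by at most $M^{-2}$ between collinear neighbours, the variance of a component is at most $\lambda_k+Cm_k^{1/3}/M$. Hence $\mathbb E|\mathcal R_1|^6\le C\lambda^3+Cm_k/M$. On the event $\|A\|_1\le\delta'$, the difference $A'-\mathcal R_1$ has $L^6$ norm at most $m_k^{1/6}/M$, if $\delta'$ is small enough.

On the event $\|A\|_1>\delta'$ we use (15). If the largest bond and its six neighbours carry half of $\|A\|_1$, then $\|A\|_1\le14\max|A_e|$. Otherwise two bonds without a common site both exceed $\delta'/8M^2$, which has probability $O_M(m_k^2)$. Thus

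$$\mathbb E\big[\|A\|_1^6;\ \|A\|_1>\delta'\big]\le CM^2m_k+O_M(m_k^2).$$

It follows that $m_{k+1}\le C\lambda^3+Cm_k/M+O_M(m_k^2)$, and by induction $m_k\le C\lambda^3$. In moments computed from (14), terms of degree five and higher are therefore $O_M(\lambda^{5/2})$.

Next we bound the covariance. Let $\partial_\mu f_\mu$, without summation, be the $\mu$-part of the lattice divergence of $f$. Symmetry and independence force

$$(f,\Sigma f)=\lambda_k\|f\|^2-\Sigma_\parallel\sum_\mu\|\partial_\mu f_\mu\|^2+2\Sigma_\perp(\partial_1f_1,\partial_2f_2),$$

with $\Sigma_\parallel=\Sigma_\perp=0$ at level zero. If $f=\sum_Ef'_Ej^E$, then $\partial_\mu f_\mu=M^{-2}\partial_\mu f'_\mu$ throughout each cell, and

$$\|f\|^2=\|f'\|^2-\tfrac16(1-M^{-2})\sum_\mu\|\partial_\mu f'_\mu\|^2 .$$

Up to errors $O_M(\lambda^{3/2})$ we thus have $\Sigma'_\parallel\ge M^{-2}\Sigma_\parallel$ and $\Sigma'_\perp=M^{-2}\Sigma_\perp$.

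Let $\gamma_3$ and $\gamma_4$ be the largest absolute third and fourth cumulants of the components of $A$. Initially $\gamma_3=0$ and $\gamma_4=O(\lambda^3)$. By (14), $\gamma_4'\le CM^{-2}\gamma_4+O_M(\lambda^{5/2})$. Wick's rule therefore holds for fourth moments up to $O_M(\lambda^{5/2})$. Together with $\|\mathcal K\|_{\rm op}\le C$, it bounds the moments of type $\mathcal R_1\mathcal R_1\mathcal R_2$ by $C\lambda^2$. So $\gamma_3'\le C\gamma_3/M+C\lambda^2$. At every level we obtain

$$\|\Sigma\|_{\rm op}\le\lambda_k+O_M(\lambda^{3/2}),\qquad\gamma_3\le C\lambda^2,\qquad\gamma_4=O_M(\lambda^{5/2}). \tag{18}$$

Now fix a horizontal $E=(v,w)$ and a unit vector $\omega$. Let $T_{il}=\sum_{E'\parallel E}\mathbb E[(\omega\cdot\mathcal R_i^{E'})(\omega\cdot\mathcal R_l^E)]$, a sum with at most three nonzero terms. Then

$$\lambda_{k+1}=T_{11}+2T_{12}+T_{22}+2T_{13}+O_M(\lambda^{5/2}).$$

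The sum of the $\mathcal R_1^{E'}$ is $M^{-1}\sum_{e\parallel E}A_e$. Per component, its covariance with $A_e$ is $\lambda_k/M$ for horizontal $e$ and zero for vertical $e$. Hence $T_{11}=\lambda_k$. By (16) and (18), $|T_{12}|\le C\lambda^2\sqrt{\ln M}$.

By (18) we may evaluate $T_{22}$ for the Gaussian field with covariance $\Sigma$. It is then the variance per cell of $M^{-1}\sum_{e\parallel E}\omega\cdot\Psi_e$. For a Gaussian field, a form with antisymmetric kernel $\mathcal K$ has variance at most $4\|\Sigma\|_{\rm op}^2\|\mathcal K\|_{\rm HS}^2$ per component. The kernels $\mathcal K_0$ of different cells have disjoint supports, and the joining bonds add at most $C$ to the HS norm per cell. So (17) gives

$$T_{22}\le\beta_0\lambda_k^2\ln M+C\lambda^2\sqrt{\ln M}.$$

The term $T_{13}$ is controlled by gauge covariance. Let $\chi_x=x_1\omega$, with $x_1$ now measured from the middle of the joining bonds. Wick's rule gives

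$$T_{13}=\frac{\lambda_k}M\,\omega\cdot\mathbb E\,D\mathcal R_3[d\chi]+O_M(\lambda^{5/2}),$$

where $D$ is the directional derivative in $A$. Under $h=e^{-\tau\chi}$,

$$\partial_\tau A=d\chi-\bar\chi\times A+\tfrac1{12}A\times(A\times d\chi)+O(A^3).$$

For small $A$, the coarse field obeys the same formula with a coarse function $\chi'$. The normalization of $g$ gives $e^{\tau\chi'_v}=\mathrm{Pol}\sum_xg_xe^{\tau\chi_x}$ to first order in $\tau$. Thus $\chi'_v=\chi_v+\eta_v$, where $\chi_v$ is the value at the centre of the cell, and $\eta_v$ is the same function of the bonds in every cell. It vanishes at $A=0$. Its linear part is

$$\eta^{(1)}_v=\frac1{2M^2}\sum_x\phi_x\times(\chi_x-\chi_v),\qquad\|\eta^{(1)}_v\|_2\le CM\sqrt\lambda .$$

Equating the terms of degree two in $\partial_\tau A'$ gives

$$\begin{aligned}D\mathcal R_3[d\chi]={}&D\mathcal R_2[\bar\chi\times A]+\eta^{(2)}_w-\eta^{(2)}_v-\bar\eta^{(1)}\times\mathcal R_1\\&-\tfrac1{12}\mathcal R_1[A\times(A\times d\chi)]+\tfrac M{12}\,\mathcal R_1\times(\mathcal R_1\times\omega).\end{aligned}$$

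The means of the two $\eta^{(2)}$ cancel by translation invariance. The last three terms have means of size at most $CM\lambda$. By antisymmetry of $\mathcal K$, the mean of the first term is $-2\sum\mathcal K(e,e')\Sigma(e,e')(\bar\chi_e-\bar\chi_{e'})$. By (16) its size is at most $CM\lambda\sqrt{\ln M}$. Hence $|T_{13}|\le C\lambda^2\sqrt{\ln M}$, and we arrive at the second RG inequality,

$$\lambda_{k+1}\le\lambda_k+\beta_0\lambda_k^2\ln M+C\lambda^2\sqrt{\ln M}. \tag{19}$$

By Gronwall's inequality,

$$\frac{\lambda_k}\lambda\le\frac1{1-\beta_0\lambda k\ln M}+\frac C{\sqrt{\ln M}}\qquad\text{for }\lambda k\ln M\le s+o(1). \tag{20}$$

For large $M$, the condition we imposed on $\lambda_k$ therefore holds throughout this range.

**Lower bounds on correlations.** Let $v_k$ be the level $k$ site containing $x$. Define $W_0=1$ and $W_{k+1}=g_{v_k}W_k$, where $g$ is the transformation chosen for $V^{(k)}$. The rotation $W_k$ is attached to $v_k$, and its mean is a multiple of the identity.

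Let $\zeta_1$ and $\zeta_2$ be the largest absolute covariances of an entry of $W_k$ with one component of $A$ and with a product of two components. These covariances vanish unless the bonds lie within distance two of $v_k$. Both are zero at $k=0$. Using (14), $\mathbb E\mathcal R_2=0$ and $\|\phi_{v_k}\|_2\le C\sqrt{\lambda\ln M}$, we find

$$\zeta_2'\le CM^{-2}\zeta_2+O_M(\lambda^{3/2}),\qquad\zeta_1'\le C\zeta_1/M+C\lambda\sqrt{\ln M}+O_M(\zeta_2+\lambda^{3/2}).$$

Thus $\zeta_2=O_M(\lambda^{3/2})$ and $\zeta_1\le C\lambda\sqrt{\ln M}$.

Expand $g_{v_k}$ to second order in $\mathbb E[g_{v_k}W_k]$. The linear term contributes at most $C\zeta_1$, by (13). The quadratic term factorizes up to $O_M(\zeta_2)$. Its mean is $-\nu_k$, where $\nu_k\le\|\Sigma\|_{\rm op}G(v_k,v_k)$ is the variance of a component of $\phi_{v_k}$. Hence $\mathbb EW_{k+1}=(1-\nu_k)\mathbb EW_k+O(\lambda\sqrt{\ln M})$. For $n$ in the range of (20),

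$$\mathbb EW_n\ge\exp\Big(-\sum_{k<n}\lambda_kG(v_k,v_k)\Big)-\frac C{\sqrt{\ln M}}. \tag{21}$$

Let $V_1,\dots,V_r$ be the level $n$ bond rotations along a shortest path from $v_n(x)$ to $v_n(y)$, and put

$$F=W_n(x)^{-1}V_1\cdots V_r\,W_n(y).$$

Under a gauge transformation all the factors $c_v$ cancel. After averaging over the auxiliary random choices, $F$ is thus a transporter of norm at most one. By (4), $\Gamma_N\ge(\mathbb EF)^2$.

To prove (5), let $\lambda\ln|x-y|\to s$, and take the largest $n$ with $M^n\le\|x-y\|_\infty$. Then $1\le r\le CM$ and the two factors $W_n$ are independent, so

$$\mathbb EF=\mathbb EW_n(x)\,\mathbb EW_n(y)+O_M(\sqrt\lambda).$$

Under a uniform shift of the hierarchy of cells, each $G(v_k,v_k)$ has mean $\mathrm{tr}\,G/M^2$. Choose a shift for which the two sums in (21) together do not exceed their mean. By (13) and (20),

$$\liminf_{\lambda\to0}\mathbb EF\ge\exp\Big(-\frac1\pi\int_0^s\frac{dv}{1-\beta_0v}\Big)-\frac C{\sqrt{\ln M}}=(1-\beta_0s)^{4/3}-\frac C{\sqrt{\ln M}}.$$

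Letting $M\to\infty$ completes the proof of (5).

To prove (6), take $n=\lfloor s/(\lambda\ln M)\rfloor$ and let $|x-y|\to\infty$. As $G\le C\ln M$, eq. (21) gives $\mathbb EW_n\ge c>0$ at both ends when $M$ is large. Write $V_i=1+\Delta_i$, with $\|\Delta_i\|_2\le\epsilon=C\sqrt\lambda$, and expand $F$. The mean of each term factorizes over runs of consecutive $\Delta_i$, with each $W_n$ joined to the run that touches it. A run of length $l$ gives a scalar of size at most $\epsilon^l$, by the Schwarz inequality between its odd and even factors.

Let $z_I$ be the mean of the product of the $V_i$ over an interval $I$. Expand in the run at either end of $I$. Induction on $|I|$ then shows that removing an end bond changes $z_I$ by a factor between $\frac12$ and $2$. Summing over the two end runs of $F$ gives

$$\mathbb EF=z_{[2,r-1]}\big[\mathbb EW_n(x)\,\mathbb EW_n(y)+O(\epsilon)\big]\ge2^{-r}c^2 .$$

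Since $r\le2|x-y|/M^n+2$, we get $\xi_-\ge M^n/C$. As $s<1/\beta_0$ was arbitrary, (6) follows.

The two inequalities (10) and (19) thus identify the flow on the Nishimori line as

$$4\pi\,\partial_\ell\lambda=3\lambda^2 . \tag{22}$$

Eqs. (1) would give $\ln\xi\simeq2\pi/\lambda$ on this line, which (6) excludes. With (22) in place of the second of eqs. (1), the line $t=\lambda/2$ is invariant under the flow.

## Topological defects

In [1] the mean free energy of an isolated defect in a system of size $D$ is estimated to be proportional to $(1-\sqrt{8\lambda/\pi})\ln D$, and $\lambda_c$ is read off from its change of sign. It is also noted there that the logarithm should hold only below the correlation length. Eq. (12) allows us to prove that it is cut off.

Take a square of side $D$ centred on a plaquette, with polar angle $\vartheta_x$. Let $\mathcal F_0(U)$ be the free energy $-T\ln Z$ with $R_x=1$ on the boundary. Let $\mathcal F_1(U)$ be the free energy with $R_x=e^{\vartheta_x\omega}$ on the boundary, which imposes a $Z_2$ defect about the unit axis $\omega$.

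Let $\alpha_e$ be the angle subtended by the bond $e$. Then $|\alpha_e|\le C/r_e$, where $r_e$ is its sup-distance from the centre. A gauge transformation and the conjugation invariance of $\rho$ give $\mathbb E\mathcal F_1=\mathbb E\mathcal F_0(Ue^{\alpha\omega})$. Hence

$$\mathbb E\mathcal F_1-\mathbb E\mathcal F_0=\int_0^1d\tau\sum_e\alpha_e\,\omega\cdot\mathbb E\,\mathbf I_e(Ue^{\tau\alpha\omega}).$$

The spin current $\mathbf I_e$ is the derivative of $\mathcal F_0$ under right multiplication of $U_e$. It is bounded by $J=\sum_k|J_k|$. Under gauge transformations away from the boundary it transforms as a vector at the end point of $e$.

Consider a square around that point which avoids the centre and the boundary. There $\tau\alpha$ is a gradient. A fixed gauge transformation therefore restores the law $\rho$ on the bonds of the square and leaves them independent of all other bonds. The proof of (12) uses nothing more. Thus

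$$|\mathbb E\,\mathbf I_e|\le CJ\big(e^{-r_e/\bar\xi}+e^{-(D/2-r_e)/\bar\xi}\big).$$

There are at most $Cr$ bonds at distance $r$, so

$$|\mathbb E\mathcal F_1-\mathbb E\mathcal F_0|\le CJ\bar\xi \tag{23}$$

for all $D$, all $T$ and all $\lambda>0$. The asymptotic coefficient of $\ln D$ vanishes on both sides of $\pi/8$. The free energy criterion can therefore locate at most a crossover.

## Comparison with experiment

Neutron scattering measures the averaged correlations of $\mathbf S_x=\mathbf n_1\cos(\mathbf k_S\cdot x)-\mathbf n_2\sin(\mathbf k_S\cdot x)$, where $\mathbf k_S$ is the wave vector of the spiral. The matrix $\langle\mathbf S_x\mathbf S_y^T\rangle$ is a transporter, so (4) gives $|\mathbb E\langle\mathbf S_x\cdot\mathbf S_y\rangle|\le(3\Gamma_N)^{1/2}$. The incommensurate peaks of the model thus keep a finite width down to $T=0$.

With the estimate $\lambda\simeq20x$ for doping $x$ used in [1], the SG regime of LSCO corresponds to $0.4<\lambda<1$. Over this range $4\pi/3\lambda$ falls from about 10 to about 4, whereas $4\pi/\lambda$ falls from about 31 to about 13. These values of $\lambda$ are not small, and we do not control the prefactor of $\xi$. The numbers only suggest that smooth distortions of the spiral shorten the correlations much more than (1) predicts. Defects may shorten them further.

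## Conclusions

We have obtained the exact weak disorder scale of the disordered spiral on the Nishimori line, $\ln\xi\sim4\pi/3\lambda$, together with the scaling function (5). No choice of temperature or anisotropy gives a larger exponent, and the mean defect free energy is bounded at every disorder strength.

Away from the Nishimori line we have proved only upper bounds. If (22) is combined with the first of eqs. (1), then $\partial_\ell\ln(\lambda/t)=(\lambda-2t)/4\pi$. This suggests a disorder dominated regime below the line, in which the isotropic model attains our bound down to $T=0$. That statement remains a conjecture.
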